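# Fault-Tolerant Distance Labels with Asymptotically Optimal Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haeupler, Long, Roeyskoe and Saranurak gave a distance labeling scheme that tolerates $f$ edge failures, with stretch $O(k^4)$ and labels of $\tilde O(f^4n^{1/k})$ bits. We reduce the stretch to $O(k)$ and the label size to $\tilde O(f(n^{1/k}+f^\varepsilon))$, for any fixed $\varepsilon>0$. The construction is deterministic and takes polynomial time. With randomization the size drops to $\tilde O(n^{1/k}+f^\varepsilon)$. So up to $n^{O(1/k)}$ failures cost only a constant factor in stretch and a polylogarithmic factor in size, compared with fault-free labels. We also give randomized labels of $\tilde O(n^{1/k})$ bits and stretch $O(k^2)$ that tolerate any number of failures. The proofs do not use expanders.

## 1. Introduction

Let $G=(V,E,\ell)$ be an undirected graph with $n$ vertices, $m\le n^{O(1)}$ edges, and edge lengths in $[1,n^{O(1)}]$. An *$f$-fault-tolerant distance labeling scheme* with stretch $\sigma$ assigns a label to each vertex and edge. The decoder receives only the labels of two vertices $u,v$ and of a set $F$ of at most $f$ edges. It must output $\hat d$ with
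$$d_{G-F}(u,v)\le \hat d\le \sigma\, d_{G-F}(u,v).$$
Throughout, $\tilde O$ hides factors polylogarithmic in $n$.

### Previous results

Without failures, stretch $2k-1$ is achievable with $\tilde O(n^{1/k})$ bits. Dense graphs of high girth show unconditionally that stretch $\sigma$ needs $n^{\Omega(1/\sigma)}$ bits; see [TZ05] for both facts.

With failures, Dory and Parter [DP21] obtained stretch $O(kf)$ by a reduction to connectivity labels. The connectivity labels of Long, Pettie and Saranurak [LPS26] make this deterministic. Haeupler, Long, Roeyskoe and Saranurak [HLRS26] gave the first scheme whose stretch is independent of $f$. Long [Lon26] then treated the more general case of vertex failures. To my knowledge, the first four rows below are the best previous bounds.

| Source | Stretch | Label size | Construction |
|---|---|---|---|
| [DP21] with [LPS26] | $O(kf)$ | $\tilde O(n^{1/k})$ | deterministic |
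| [HLRS26] | $O(k^4)$ | $\tilde O(f^4n^{1/k})$ | deterministic |
| [HLRS26] | $O(k^3)$ | $\tilde O(f^4n^{1/k})$ | exponential time |
| [Lon26], vertex failures | $O(k^6)$ | $f^3n^{1/k}\log^{O(k)}n$ | randomized |
| **Theorem 1(a)** | $O(k)$ | $\tilde O(f(n^{1/k}+f^\varepsilon))$ | deterministic |
| **Theorem 1(b)** | $O(k)$ | $\tilde O(n^{1/k}+f^\varepsilon)$ | randomized |
| **Theorem 2** | $O(k^2)$ | $\tilde O(fn^{1/k})$ | deterministic |
| **Theorem 2** | $O(k^2)$ | $\tilde O(n^{1/k})$ | randomized |

### New results

Our randomized schemes always meet their size bound and never underestimate a distance. For each fixed $F$, they meet the stretch bound for all pairs $u,v$ with probability at least $1-n^{-10}$.

**Theorem 1.** Fix $\varepsilon\in(0,1]$. For all integers $k,f\ge1$ there are $f$-fault-tolerant distance labeling schemes with stretch $O_\varepsilon(k)$ and polynomial construction time, of the following two kinds.

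- (a) A deterministic scheme with label size $\tilde O(f(n^{1/k}+f^\varepsilon))$ and decoding time $\tilde O(f^2+fn^{1/k})$.
- (b) A randomized scheme with label size $\tilde O(n^{1/k}+f^\varepsilon)$ and decoding time near-linear in the total size of the given labels.

**Theorem 2.** With stretch $O(k^2)$, both parts of Theorem 1 hold without the terms $f^\varepsilon$. In particular, randomized labels of $\tilde O(n^{1/k})$ bits tolerate any number of edge failures.

Theorem 1(a) improves the main theorem of [HLRS26] in stretch, in label size, and in decoding time, which was $\tilde O(f^5n^{1/k})$.

The regime emphasized in [HLRS26] is constant $k$ and $f\le n^{O(1/k)}$. There our labels have $n^{O(1/k)}$ bits, so the fault-free lower bound shows that stretch $O(k)$ is optimal up to a constant factor.

**Corollary 3.** There is a deterministic distance oracle for $f$ edge failures with stretch $O_\varepsilon(k)$, space $\tilde O(f^2n(n^{1/k}+f^\varepsilon))$, query time $\tilde O(f^2+fn^{1/k})$, and polynomial construction time.

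The corresponding stretch, space and query time in [HLRS26] are $O(k^4)$, $\tilde O(f^4n^{1+1/k})$ and $\tilde O(f^5n^{1/k})$.

### Method and credit

Each vertex stores a few *routes*. Suppose $P$ is a shortest surviving $u$–$v$ path. We arrange that a route of $u$ and a route of $v$ meet and are not much longer than $P$. If a failed edge destroys one of these routes, its label reveals an edge of $P$ together with the labels of that edge's endpoints. This splits the query into shorter ones.

An edge used by many routes cannot store all this information. We therefore put *prices* on the edges, bound only the price-weighted storage, and balance the load by multiplicative weights. We may also treat a cheap *backbone* as unbreakable, because we build several structures and the failures miss most of their backbones.

A route climbs through $O(k)$ price levels. Using an ordinary sparse cover at each level gives stretch $O(k^2)$. The main step, in Section 6, reduces the cost of every level but the last to $O(1)$.

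Several ingredients come from earlier work:

- Storing vertex labels inside edge labels, and searching the graph they reveal, comes from [HLRS26]. So does the use of hitting sets for shortest paths.
- Section 2 adapts the "far from all failures" argument of Chechik, Cohen, Fiat and Kaplan [CCFK17].
- The cover lemma is a local form of the construction of Awerbuch and Peleg [AP90].
- Mixing two edge costs into one is standard in hop-constrained embeddings [HHZ21].
- Multiplicative weights are used as in [Räc08, LPS26].

The only result used without proof, apart from a Chernoff bound, is the greedy hitting-set bound [Lov75]. It says that for a family of $N$ sets, the greedy algorithm finds a hitting set at most $1+\ln N$ times as large as any fractional one.

**Conventions.** Assume $n\ge2$ and $1\le f\le m$. Round all lengths up to integers, which costs a factor of at most 2 in stretch. Let $\Delta$ be the least power of two with $\Delta\ge n\max_e\ell(e)$, and put $\Lambda=\log_2\Delta=O(\log n)$. For an edge set $Y$, let $V(Y)$ be its set of endpoints.

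## 2. Reduction to tame paths

Fix a shortest path $\pi(x,y)$ of $G$ for each connected pair $x,y$. A *piece* is a single edge or a subpath of some $\pi(x,y)$, in either direction. There are polynomially many pieces.

A simple path is *tame* if it is a concatenation of at most $q:=69\Lambda^2$ pieces. Prefixes and reversals of tame paths are tame. Note that $q$ does not depend on $f$.

**Lemma 4.** Let $F\subseteq E$, $d=d_{G-F}$, $V(F)\subseteq W\subseteq V$ and $\sigma\ge1$. Let $\hat d$ be the distance function of some undirected graph whose vertex set contains $W$. Suppose that whenever distinct $u,v\in W$ are joined by a tame shortest path of $G-F$, one of the following holds:

- (a) $\hat d(u,v)\le\sigma d(u,v)$;
- (b) some shortest $u$–$v$ path of $G-F$ has an interior vertex in $W$.

Then $\hat d(u,v)\le2\sigma d(u,v)$ for all $u,v\in W$.

*Proof.* Put $\delta=1/(16\Lambda)$ and $\psi(x)=x(1+(\log_2x)/\Lambda)$. Then $x\le\psi(x)\le2x$ on $[1,\Delta]$. For distinct $u,v\in W$ connected in $G-F$, we prove $\hat d(u,v)\le\sigma\psi(D)$ by induction on the integer $D=d(u,v)$. Write $g(y)=\min\{d(u,y),d(y,v)\}$.

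*Case 1: some interior vertex $y$ of a shortest $u$–$v$ path of $G-F$ has $d(y,z)\le\delta g(y)$ for some $z\in W$.*

By symmetry assume $g:=g(y)=d(u,y)\le D/2$. Let $a=d(u,z)$ and $b=d(z,v)$. The triangle inequality gives
$$g/2\le a\le(1+\delta)g\le D/\sqrt2,\qquad 0<b<D,\qquad a+b\le D+2\delta g.$$
Therefore
$$\psi(a)+\psi(b)\le(a+b)\Big(1+\frac{\log_2D}{\Lambda}\Big)-\frac a{2\Lambda}\le\psi(D)+4\delta g-\frac g{4\Lambda}=\psi(D).$$
Apply the induction hypothesis to $(u,z)$ and $(z,v)$.

*Case 2: there are no such $y,z$.*

Then (b) fails, so it suffices to exhibit a tame shortest path. Take any shortest $u$–$v$ path $P$ of $G-F$.

For an interior vertex $y$ of $P$, every path of $G$ that starts at $y$ and has length at most $\delta g(y)$ avoids $F$. Otherwise its part before the first failed edge would reach $V(F)\subseteq W$, and we would be in Case 1.

Keep the first edge of $P$, and then proceed in rounds until $v$ is reached. In a round starting at $y$, let $y'$ be the last vertex of $P$ with $d(y,y')\le\delta g(y)$. Then $y'\ne v$. Replace $P[y,y']$ by $\pi(y,y')$, keep the next edge $y'y''$ of $P$, and start the next round at $y''$. The resulting walk avoids $F$ and is no longer than $P$, so it is a shortest path of $G-F$.

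Each round advances by more than $\delta g(y)$. If $d(u,y)\le D/2$, it multiplies the distance from $u$ by at least $1+\delta$. Otherwise it divides the distance to $v$ by at least $1+\delta$. At the start of a round both distances lie in $[1,\Delta]$, so there are at most $1+\Lambda/\delta$ rounds of each kind. The path thus has at most $1+4(1+16\Lambda^2)\le q$ pieces. ∎

## 3. From plans to labels

Let $K$ be an integer with $2\le K\le n^{O(1)}$. Let $L$ be the least integer with $K^L>\max\{n,2m\}$, so $L=O(\log n)$. A *root path* in a rooted forest is the path between a vertex and its root, traversed in either direction.

**Definition.** A *plan* of stretch $\sigma$ consists of:

- rooted forests in $G$, with each vertex in $\tilde O(K)$ of them;
- for each vertex $u$, a set of $\tilde O(K)$ *routes*, each a walk that starts at $u$ and is a concatenation of $O(\log n)$ root paths;
- a set $Z$ of forest edges, called the *backbone*;
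- for each edge $e$, a *witness set* $\mathrm{Wit}(e)\subseteq E$, which is empty if $e$ lies in no forest.

It must have the following property.

> **(★)** For every tame path $P$ with distinct endpoints $u,v$, there are a route of $u$ and a route of $v$ that end at the same vertex and have total length at most $\sigma\ell(P)$. For every edge $e$ on these two routes, either $e\in Z$ or $\mathrm{Wit}(e)$ contains an edge of $P$.

A *price function* is a map $w:E\to\{1,2,\dots\}$ with $w(E)\le2m$. The next proposition is proved in Sections 4–6.

**Proposition 5.** Fix an integer $c\ge1$. There is an integer $\lambda=O_c(\log^{O(1)}n)$, independent of $K$, with the following property. For every price function $w$, one can compute in deterministic polynomial time

- (A) a plan of stretch $O_c(L)$ with $w(Z)\le\lambda mK^{2-c}$, and
- (B) a plan of stretch $O(L^2)$ with $Z=\emptyset$,

each satisfying
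$$\sum_e w(e)\,|\mathrm{Wit}(e)|\le\lambda mK^3.\tag{1}$$

We first derive the theorems from it.

### 3.1 Balancing the load

**Lemma 6.** Put $\beta=16f$. Suppose that for every price function we can compute in polynomial time a plan of stretch $\sigma$ that satisfies (1) and $w(Z)\le m/\beta$. Then we can compute in polynomial time $T=\beta\lceil\log_2(2m)\rceil$ plans of stretch $\sigma$, indexed by $\tau$, such that:

- (i) $\sum_\tau|\mathrm{Wit}_\tau(e)|\le4\lambda K^3T$ for every edge $e$.
- (ii) For every $F$ with $|F|\le f$, at least $3T/4$ of the plans are *good for $F$*. This means that $F\cap Z_\tau=\emptyset$ and $\sum_{e\in F}|\mathrm{Wit}_\tau(e)|\le\beta\lambda K^3$.

*Proof.* Given a plan for prices $w$, add to $Z$ every edge with $|\mathrm{Wit}(e)|>\beta\lambda K^3$. Then empty the witness sets of all edges in $Z$. This preserves (★).

Define the *load* $x(e)\in[0,1]$ to be $1$ for $e\in Z$, and $|\mathrm{Wit}(e)|/(\beta\lambda K^3)$ otherwise. The original backbone contributes at most $m/\beta$ to $\sum_ew(e)x(e)$. By (1), all other edges together contribute at most $m/\beta$. Hence $\sum_ew(e)x(e)\le2m/\beta$.

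Start with $y_1(e)=1$ for all $e$. In round $\tau$, let $\Phi_\tau=\sum_ey_\tau(e)$ and use the price function $w_\tau(e)=\lceil my_\tau(e)/\Phi_\tau\rceil$. Compute a plan with loads $x_\tau$, and set $y_{\tau+1}(e)=y_\tau(e)(1+x_\tau(e))$. Then
$$\Phi_{\tau+1}\le\Phi_\tau+\frac{\Phi_\tau}m\sum_ew_\tau(e)x_\tau(e)\le\Phi_\tau(1+2/\beta).$$
Since $2^x\le1+x$ on $[0,1]$, every edge satisfies
$$\sum_\tau x_\tau(e)\le\log_2\Phi_{T+1}\le\log_2m+3T/\beta\le4T/\beta.$$
This gives (i). It also gives $\sum_\tau\sum_{e\in F}x_\tau(e)\le T/4$. So at least $3T/4$ plans have $\sum_{e\in F}x_\tau(e)<1$, and each of these is good for $F$. ∎

### 3.2 Records and the decoder

Number the vertices of each forest in depth-first preorder. For a given plan, define two kinds of records.

- The *record of a vertex* $u$ contains its identifier. For each route of $u$, it contains the route's last vertex and length. It also describes each root path of the route by the forest's name and the number of the path's lower endpoint.
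- The *record of an edge* $e$ contains its identifier. For each forest containing $e$, it contains the forest's name and the interval of numbers of the subtree below $e$.

Each record has $\tilde O(K)$ bits. An edge lies on a route exactly when one of the route's numbers belongs to the edge's interval for the same forest.

Consider a query $(u_0,v_0,F)$. In both schemes, the labels will give the decoder a set $I$ of plans and a set $Y$ of edges, with their identifiers, endpoints and lengths. For each plan in $I$, they will also give the records of all edges in $F$ and of all vertices in
$$W=\{u_0,v_0\}\cup V(F)\cup V(Y).$$

The decoder builds a graph $\hat G$ with two kinds of edges:

- the edges of $Y\setminus F$;
- for each plan in $I$, each $u\in W$, and each route of $u$ that avoids $F$, an edge from $u$ to the route's last vertex, with the route's length.

It outputs $d_{\hat G}(u_0,v_0)$. Sorting and merging the intervals, followed by Dijkstra's algorithm, takes time near-linear in the data used. Each edge of $\hat G$ represents a walk of the same length in $G-F$, so the output is never too small.

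Call a tame path $P$ *handled* if $Y$ contains an edge of $P$, or if for some plan in $I$ the two routes given by (★) avoid $F$.

**Lemma 7.** Suppose that every pair of distinct vertices joined by a tame shortest path of $G-F$ is joined by a handled one. Then the output is at most $2\sigma d_{G-F}(u_0,v_0)$.

*Proof.* We check the hypothesis of Lemma 4. Let $u,v\in W$ be joined by a handled tame shortest path $P$. If the two routes avoid $F$, then (a) holds. Otherwise $Y$ contains an edge of $P$. If that edge is all of $P$, it belongs to $\hat G$ and (a) holds. If not, one of its endpoints is interior to $P$ and lies in $W$, so (b) holds. ∎

### 3.3 Deterministic labels

Take the plans of Lemma 6. The label of a vertex consists of its $T$ records. For each plan $\tau$, the label of an edge $e$ stores:

- whether $e\in Z_\tau$, and the number $|\mathrm{Wit}_\tau(e)|$;
- the plan-$\tau$ records of $e$ and of its endpoints;
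- for each $e'\in\mathrm{Wit}_\tau(e)$, its identifier, its length, and the plan-$\tau$ records of its endpoints.

Each label begins with a table of offsets to its $T$ parts. By Lemma 6(i), the label size is $\tilde O(TK^4)=\tilde O(fK^4)$.

The decoder finds a plan $\tau$ that is good for $F$, in time $\tilde O(fT)=\tilde O(f^2)$. It uses $I=\{\tau\}$ and $Y=\bigcup_{e\in F}\mathrm{Wit}_\tau(e)$. Since $F\cap Z_\tau=\emptyset$, property (★) shows that every tame path is handled. So the stretch is at most $2\sigma$, and the total decoding time is $\tilde O(f^2+fK^4)$.

### 3.4 Randomized labels

Let $N=\lceil C\log n\rceil$ for a large constant $C$. Let $I$ consist of $N$ plans chosen independently and uniformly from the $T$ plans.

Independently, sample each triple $(\tau,e,e')$ with $e'\in\mathrm{Wit}_\tau(e)$ with probability $\min\{1,N/T\}$. Let $\mathrm{Wit}^*(e)$ be the set of edges $e'$ that occur in a sampled triple $(\tau,e,e')$.

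By Lemma 6(i), the expected number of sampled triples for $e$ is at most $4\lambda K^3N$. By the Chernoff bound, the number exceeds $8\lambda K^3N$ with probability at most $\exp(-N)$. In that event, replace $\mathrm{Wit}^*(e)$ by the empty set.

The label of a vertex consists of its records for the plans in $I$. The label of an edge $e$ stores its records for these plans and the labels of its endpoints. For each $e'\in\mathrm{Wit}^*(e)$, it also stores the identifier and length of $e'$ and the labels of its endpoints. Every label has $\tilde O(K^4)$ bits. The decoder uses $I$ and $Y=\bigcup_{e\in F}\mathrm{Wit}^*(e)$.

Fix $F$. For each pair of distinct vertices joined by a tame shortest path of $G-F$, fix one such path $P$. In each plan, fix two routes for $P$ as in (★). These choices do not depend on the sampling. There are two cases.

- In at least $T/4$ plans, both routes avoid $F$. Then $I$ misses all these plans with probability at most $(3/4)^N$.
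- Otherwise, at least $T/2$ good plans have a failed edge on one of the routes. By (★), there are at least $T/2$ triples $(\tau,e,e')$ with $e\in F$ and $e'\in\mathrm{Wit}_\tau(e)\cap P$. The probability that none is sampled is at most $\exp(-N/2)\le(3/4)^N$.

So all the fixed paths are handled, except with probability at most $m\exp(-N)+n^2(3/4)^N\le n^{-10}$. Lemma 7 then applies to all queries with this $F$.

### 3.5 Choice of parameters

*Proof of Theorem 1.* Use Proposition 5(A) with
$$c=2+\lceil5/\varepsilon\rceil,\qquad K=\Big\lceil\max\big\{2,\ n^{1/(5k)},\ (16\lambda f)^{1/(c-2)}\big\}\Big\rceil.$$
Then $w(Z)\le m/(16f)$, so Lemma 6 applies. Also $L=O(k)$ and $K^5=\tilde O(n^{1/k}+f^\varepsilon)$. Sections 3.3 and 3.4 give the stated bounds. ∎

*Proof of Theorem 2.* Use Proposition 5(B) with $K=\lceil\max\{2,n^{1/(5k)}\}\rceil$. To allow any number of failures, take $f=m$. ∎

*Proof of Corollary 3.* A query specifies each failed edge by its identifier and endpoints. Store the deterministic labels of all vertices, and of the $\tilde O(TnK)$ edges that lie in a forest of some plan. This takes $\tilde O(f^2nK^5)$ bits. Any other edge has no witnesses and is in no backbone, so the decoder needs only its identifier and the labels of its endpoints. ∎

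## 4. Tools for constructing plans

Fix a price function $w$ for the rest of the paper.

### 4.1 Landmarks

For $0\le i<L$, greedily choose a set $X_i\subseteq E$ that meets every piece of price at least $K^i/q$. The values $qw(e)/K^i$ form a fractional hitting set, so $|X_i|=O(qm\log n/K^i)$. We call the edges of $X_i$ the *level-$i$ landmarks*. A tame path that avoids $X_i$ has price less than $K^i$. Also put $X_{-1}=E$.

For $S\subseteq V$, let $\mu_i(S)$ be the number of pairs $(v,e)$ such that $v\in S$ is an endpoint of $e\in X_i$. Then
$$K^i\mu_i(V)=\tilde O(m)\qquad(-1\le i<L).\tag{2}$$

### 4.2 Scales and mixed costs

Let $h\le\Delta$ be a power of two and let $0\le j<L$. An *$(h,j)$-path* is a tame path $P$ with
$$h/2<\ell(P)\le h,\qquad K^j\le w(P)<K^{j+1}.$$
Every tame path with distinct endpoints is an $(h,j)$-path for one of $O(\log^2n)$ pairs $(h,j)$. It therefore suffices to satisfy (★) for the $(h,j)$-paths of one fixed pair. The final plan is the union of the forests, routes, backbones and witness sets over all pairs.

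From now on fix $(h,j)$. For $0\le i\le j+1$, define the edge cost
$$\rho_i(e)=\frac{\ell(e)}h+\frac{w(e)}{K^i}.$$
Let $B_i(u,r)$ be the closed ball of radius $r$ around $u$ under these costs. Costs decrease as $i$ grows, so $B_i(u,r)\subseteq B_{i+1}(u,r)$. A walk of $\rho_i$-cost at most $r$ has length at most $rh$ and price at most $rK^i$.

**Lemma 8.** Let $P$ be an $(h,j)$-path with endpoints $u,v$. Then $v\in B_{j+1}(u,2)$. Moreover, for each $0\le i\le j$, the path $P$ contains an edge of $X_i$ with an endpoint in $B_i(u,2)$.

*Proof.* The path $P$ has $\rho_{j+1}$-cost at most 2. Now take the longest prefix of $P$, starting at $u$, that avoids $X_i$. It is tame, so its price is less than $K^i\le w(P)$. Hence it has $\rho_i$-cost at most 2 and is not all of $P$. The next edge of $P$ lies in $X_i$. ∎

### 4.3 Covers

**Lemma 9.** Let $B(\cdot,\cdot)$ denote balls under some positive edge costs. Let $Y\subseteq V$, let $b>0$, and let $p\ge1$ be an integer. Suppose that $|B(y,2pb)\cap Y|\le K^p$ for every $y\in Y$. Then one can compute in polynomial time *clusters* $S\subseteq V$, with *centers* $z_S\in S\cap Y$, such that:

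1. each ball $B(y,b)$ with $y\in Y$ is contained in a cluster;
2. every vertex of $S$ is within cost $2pb$ of $z_S$ in $G[S]$;
3. each vertex lies in $O(K\log n)$ clusters.

*Proof.* We work in phases. At the start of a phase, let $A$ be the set of points of $Y$ not yet *served*.

While $A\ne\emptyset$, pick $z\in A$ and put $A_0=\{z\}$. Let $A_{s+1}$ consist of the points $y\in A$ for which $B(y,b)$ meets $\bigcup_{y'\in A_s}B(y',b)$. These sets increase with $s$. Since $A_p\subseteq B(z,2pb)$, we have $|A_p|\le K^p$. So $|A_{s+1}|\le K|A_s|$ for some $s<p$. Output $S=\bigcup_{y\in A_s}B(y,b)$ with center $z$. Mark $A_s$ as served and delete $A_{s+1}$ from $A$.

Every vertex of $S$ is within cost $(2s+1)b\le2pb$ of $z$ in $G[S]$. Clusters of the same phase are disjoint, because of the deletion of $A_{s+1}$. Each phase serves at least a $1/K$ fraction of the unserved points, so there are $O(K\log n)$ phases. ∎

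The hypothesis of Lemma 9 always holds for $Y=V$ and $p=L$.

### 4.4 Links

In both constructions, routes are concatenations of walks called *links*. Each link $Q$ either is placed in the backbone or receives a list of edges, $\mathrm{list}(Q)$. We define $\mathrm{Wit}(e)$ as the union of the lists of the links that contain $e$. Then
$$\sum_ew(e)\,|\mathrm{Wit}(e)|\le\sum_Qw(Q)\,|\mathrm{list}(Q)|.\tag{3}$$

## 5. Stretch $O(L^2)$ without a backbone

*Proof of Proposition 5(B).* For each $0\le i\le j+1$, apply Lemma 9 to $\rho_i$ with $Y=V$, $b=4$ and $p=L$. This gives the clusters of level $i$. The clusters of level $-1$ are the singletons. The forests of the plan are shortest-path trees of the graphs $G[S]$, rooted at $z_S$, under the costs of the level of $S$.

*Links.* Let $S'$ and $S$ be intersecting clusters of levels $i$ and $i+1$. Choose $y\in S'\cap S$. The link for this pair goes from $z_{S'}$ to $y$ and then to $z_S$, along the two trees. Its $\rho_{i+1}$-cost is at most $16L$. Its list consists of the edges of $X_i$ with an endpoint in $S'\cap S$.

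Each vertex lies in $\tilde O(K^2)$ such intersections. By (2), the links between levels $i$ and $i+1$ therefore contribute
$$16LK^{i+1}\cdot\tilde O(K^2)\,\mu_i(V)=\tilde O(mK^3)$$
to (3). This proves (1).

*Routes.* Put $S_{-1}(u)=\{u\}$. For $0\le i\le j$, choose a level-$i$ cluster $S_i(u)\supseteq B_i(u,2)$. For each level-$(j+1)$ cluster $S\supseteq B_{j+1}(u,2)$, give $u$ the route that follows the links through $S_{-1}(u),\dots,S_j(u),S$. Its length is at most $16L(L+1)h$.

Let $P$ be an $(h,j)$-path with endpoints $u,v$. By Lemma 8, a cluster containing $B_{j+1}(u,4)$ gives routes of both $u$ and $v$ to its center. Their total length is $O(L^2)\ell(P)$.

The list of the first link of $u$'s route contains all edges at $u$, so it meets $P$. For the link leaving level $i\ge0$, both clusters contain $B_i(u,2)$, so its list meets $P$ by Lemma 8. The same holds for $v$. This proves (★). ∎

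## 6. Stretch $O(L)$

We now prove Proposition 5(A). Section 5 pays radius $\Theta(L)$ at every level. Two observations let us avoid this.

- Where a level has few landmarks near $u$, Lemma 9 gives clusters of constant radius. The short list of landmarks of such a cluster can also serve as the list for links at *lower* levels.
- Where a level has many landmarks near $u$, few hubs suffice. So there are few links, and each can afford a long list or a place in the backbone.

We combine these observations using $c$ density thresholds, which we call ranks.

### 6.1 Clusters

Put $R_0=0$. For $a=1,\dots,c+1$, define
$$r_a=R_{a-1}+2,\qquad b_a=2r_a+2,\qquad R_a=\begin{cases}2c\,b_a&\text{if }a\le c,\\ 2L\,b_a&\text{if }a=c+1.\end{cases}$$
These sequences are increasing. All their terms except $R_{c+1}$ depend only on $c$. Put $\gamma=3r_{c+1}=O_c(1)$.

Each cluster has a *rank* and a *level*. Clusters of different rank or level are treated as different objects, even if their vertex sets agree.

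- **Rank 0.** These are the singletons $\{u\}$, with center $u$ and level $-1$.
- **Rank $a\in\{1,\dots,c\}$ and level $t\in\{0,\dots,j\}$.** Apply Lemma 9 to $\rho_t$ with $b=b_a$, $p=c$ and
$$Y_{t,a}=\{y:\ \mu_t(\{y\})\ge1\ \text{ and }\ \mu_t(B_t(y,R_a))\le K^a\}.$$
The hypothesis of the lemma holds because $|B_t(y,R_a)\cap Y_{t,a}|\le K^a\le K^c$ for $y\in Y_{t,a}$. Each resulting cluster $S$ lies in $B_t(z_S,R_a)$, so
$$\mu_t(S)\le K^a.\tag{4}$$
- **Rank $c+1$ and level $j+1$.** Apply Lemma 9 to $\rho_{j+1}$ with $b=b_{c+1}$, $p=L$ and $Y=V$. These are the *top* clusters.

In a cluster $S$ of rank $a\ge1$ and level $t$, every vertex is within $\rho_t$-cost $R_a$ of $z_S$ in $G[S]$. Each vertex lies in $\tilde O(K)$ clusters in total. So (2) gives
$$K^i\sum_S\mu_i(S)=\tilde O(mK)\qquad(-1\le i\le j),\tag{5}$$
where the sum is over all clusters.

A vertex $u$ is *padded* in a cluster $S$ of rank $a\ge1$ and level $t$ if $B_t(u,2r_a)\subseteq S$. Each vertex is also padded in its own singleton.

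A vertex $u$ is *eligible* if $\mu_i(B_i(u,2))\ge1$ for all $0\le i\le j$.

For a non-top cluster $S$ of level $t$, let $X(S)$ be the set of edges of $X_t$ with an endpoint in $S$. Then $|X(S)|\le\mu_t(S)$.

**Lemma 10.** The endpoints of an $(h,j)$-path $P$ are eligible and are padded in a common top cluster. If an endpoint of $P$ is padded in a non-top cluster $S$, then $X(S)$ contains an edge of $P$.

*Proof.* Let $u,v$ be the endpoints. They are eligible by Lemma 8. The same lemma shows that both are padded in a top cluster containing $B_{j+1}(u,2r_{c+1}+2)$.

If $u$ is padded in a cluster $S$ of level $t\in\{0,\dots,j\}$, then $B_t(u,2)\subseteq S$, and Lemma 8 gives an edge of $P$ in $X(S)$. If $S=\{u\}$, then $X(S)$ contains all edges at $u$. ∎

**Lemma 11.** Let $u$ be eligible, $0\le i\le j$ and $1\le a\le c+1$. If $u$ is padded in no level-$i$ cluster of rank less than $a$, then $\mu_i(B_i(u,r_a))\ge K^{a-1}$.

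*Proof.* For $a=1$ this follows from eligibility, since $r_1=2$.

Let $a\ge2$ and suppose the inequality fails. Choose $y\in B_i(u,2)$ with $\mu_i(\{y\})\ge1$. Since $B_i(y,R_{a-1})\subseteq B_i(u,r_a)$, we have $y\in Y_{i,a-1}$. So some cluster of rank $a-1$ and level $i$ contains $B_i(y,b_{a-1})$, which contains $B_i(u,2r_{a-1})$. Then $u$ is padded in that cluster, a contradiction. ∎

### 6.2 Hubs and forests

Let $S$ have rank $a\ge1$ and level $t$. For $0\le i\le t$, define
$$U_i(S)=\{u\text{ padded in }S:\ \mu_{i'}(B_{i'}(u,r_a))\ge K^{a-1}\text{ for all }i'\text{ with }i\le i'<t\}.$$
Then $U_0(S)\subseteq\dots\subseteq U_t(S)$.

For $i<t$, let $H_i(S)$ be a maximal subset of $U_i(S)$ whose balls $B_i(\cdot,r_a)$ are pairwise disjoint. Put $H_t(S)=\{z_S\}$. We call the members of these sets *hubs*. The disjoint balls lie in $S$, so
$$|H_i(S)|\le\mu_i(S)/K^{a-1}\qquad(0\le i<t).\tag{6}$$

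If $H_i(S)\ne\emptyset$, let $\mathcal T_i(S)$ be a shortest-path forest of $G[S]$ under $\rho_i$, with root set $H_i(S)$. It spans $S$, since $G[S]$ is connected. These are the forests of the plan. Each vertex lies in $\tilde O(K)$ of them.

For $u\in U_i(S)$, the root path of $u$ in $\mathcal T_i(S)$ has $\rho_i$-cost at most
$$2r_a\ \text{ if }i<t,\qquad R_a\ \text{ if }i=t.\tag{7}$$
The second bound is the radius of the cluster. For the first, maximality gives a hub within $\rho_i$-cost $2r_a$ of $u$. A cheapest path to that hub stays in $S$, because $u$ is padded in $S$.

### 6.3 Links

A cluster $S$ of rank $a\ge1$ and level $t$ has two kinds of links.

**Hub links.** For $0\le i<t$ and $y\in H_i(S)$, take the path from $y$ to its root in $\mathcal T_{i+1}(S)$. Since $y\in U_{i+1}(S)$, this forest exists and (7) bounds the cost of the path. If $S$ is a top cluster, place the link in the backbone. Otherwise give it the list $X(S)$.

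**Entry links.** Let $S'$ be a cluster of rank $a'<a$ and level $t'<t$ that meets $U_{t'+1}(S)$. The entry link from $S'$ to $S$ is the path from $z_{S'}$ to its root in $\mathcal T_{t'+1}(S)$. Its list is $X(S')$.

To see that the entry link is defined, take $u\in S'\cap U_{t'+1}(S)$. There is a path from $u$ to $z_{S'}$ of $\rho_{t'+1}$-cost at most $R_{a'}<r_a$; it is trivial if $S'$ is a singleton. This path lies in $S$, because $u$ is padded in $S$. In particular $z_{S'}\in S$. By (7), the entry link has $\rho_{t'+1}$-cost at most $3r_a$ if $t'+1<t$, and at most $r_a+R_a$ if $t'+1=t$.

Say that a link in a forest $\mathcal T_i(\cdot)$ has *index* $i$. We have $3r_a\le\gamma$ for all $a$, and $r_a+R_a\le\gamma$ for $a\le c$. Also $r_{c+1}+R_{c+1}\le7Lr_{c+1}\le3L\gamma$. Hence a link of index $i$ has $\rho_i$-cost at most
$$\gamma\ \text{ if }i\le j,\qquad 3L\gamma\ \text{ if }i=j+1.\tag{8}$$

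### 6.4 Routes

Let $u$ be eligible and padded in a cluster $S$ of rank $a$ and level $t$. We define a walk $Q(u,S)$ from $u$ to $z_S$ by induction on $a$. For $a=0$ it is the trivial walk.

For $a\ge1$, consider the clusters of rank less than $a$ and level less than $t$ in which $u$ is padded. The singleton $\{u\}$ is one of them. Choose one, $S'$, whose level $t'$ is largest.

Lemma 11 applies at every level $i$ with $t'<i<t$. Therefore $u\in U_{t'+1}(S)$, and the entry link from $S'$ to $S$ exists. The walk $Q(u,S)$ consists of:

1. the walk $Q(u,S')$;
2. the entry link from $S'$ to $S$, which ends in $H_{t'+1}(S)$;
3. successive hub links of $S$, until $H_t(S)=\{z_S\}$ is reached.

By induction, $Q(u,S)$ has two properties.

- It consists of exactly one link of each index $0,\dots,t$.
- Each of its links either is in the backbone or has list $X(S'')$ for a non-top cluster $S''$ in which $u$ is padded.

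The routes of an eligible vertex $u$ are the walks $Q(u,S)$ for the top clusters $S$ in which $u$ is padded. There are $\tilde O(K)$ of them, and each has at most $L+1$ root paths. By (8), each has length at most
$$\big((j+1)\gamma+3L\gamma\big)h\le4L\gamma h.$$

Let $P$ be an $(h,j)$-path. By Lemma 10, its endpoints have routes to the center of a common top cluster. Their total length is at most $8L\gamma h\le16L\gamma\,\ell(P)$. By the same lemma, each link of these routes is in the backbone or has a list that meets $P$. So (★) holds with $\sigma=16\gamma L=O_c(L)$.

### 6.5 Prices

By (8), a link of index $i+1$ has price $\tilde O(K^{i+1})$. There are three sums to bound.

*The backbone.* It consists of the hub links of the top clusters, which have rank $c+1$. By (6) and (5),
$$w(Z)\le\sum_{i=0}^j\ \sum_{S\text{ top}}\frac{\mu_i(S)}{K^c}\,\tilde O(K^{i+1})=\tilde O(mK^{2-c}).$$

*The other hub links.* By (6), a non-top cluster $S$ of rank $a$ has at most $\mu_i(S)/K^{a-1}$ hub links of index $i+1$. By (4), each has a list of size at most $K^a$. By (5), the contribution of these links to (3) is at most
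$$\sum_{i=0}^j\ \sum_S K\mu_i(S)\,\tilde O(K^{i+1})=\tilde O(mK^3).$$

*The entry links.* An entry link from $S'$ to $S$ requires $z_{S'}\in S$. So a cluster $S'$ of level $i$ has $\tilde O(K)$ outgoing entry links. Each has index $i+1$ and a list of size at most $\mu_i(S')$. By (5), the contribution of these links to (3) is at most
$$\sum_{i=-1}^j\ \sum_{S'\text{ of level }i}\tilde O(K)\,\mu_i(S')\,\tilde O(K^{i+1})=\tilde O(mK^3).$$

Summing over the $O(\log^2n)$ pairs $(h,j)$ gives (1) and the backbone bound. Every hidden factor is $O_c(\log^{O(1)}n)$, uniformly in $K$. All steps are greedy selections or shortest-path computations on polynomially many objects, so the construction is deterministic and takes polynomial time.

This proves Proposition 5(A), and completes the proofs of Theorems 1 and 2 and Corollary 3. ∎

## 7. What remains open

The stretch in Theorem 1 is $(2/\varepsilon)^{O(1/\varepsilon)}k$, and I have not optimized the constant. Three questions remain.

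1. Is stretch $2k-1$ possible with labels of $\tilde O(\mathrm{poly}(f)\,n^{1/k})$ bits?
2. Can the dependence on $f$ be removed entirely at stretch $O(k)$, or for deterministic labels?
3. Is stretch $O(k)$ achievable under vertex failures?
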